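# The sharp threshold for stochastic flows under monotonicity conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krylov's monotonicity condition guarantees a unique solution of a stochastic differential equation for each initial value. We show that it guarantees a continuous stochastic semiflow if and only if the dimension is at most two. More generally, its $L^p$ version, $p\ge2$, does so if and only if $p\ge d$. The previous sufficient condition was $p>d+4$. For every $2\le p<d$ we construct an equation with bounded, almost Lipschitz coefficients and a single Brownian motion whose solution has no modification continuous in the initial value. We also give a globally monotone polynomial equation in $\mathbb R^4$ whose flow explodes, and show that the exponent $d-1$ in Li's strong completeness criterion is optimal for $d\ge4$.

## 1. Introduction

Consider the Itô equation
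$$dX_t=b(X_t)\,dt+\sum_k\sigma_k(X_t)\,dW^k_t \tag{1}$$
on $\mathbb R^d$, with finitely or countably many independent Brownian motions. We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms and $\|\cdot\|$ for operator norms. Throughout, $b$ and $\sigma=(\sigma_k)$ are continuous with respect to $|\cdot|$.

For $p\ge2$ and a unit vector $e$, put $Q_e(S)=|S|^2+(p-2)|S^*e|^2$. The *$L^p$ monotonicity condition* is
$$2\langle b(x)-b(y),x-y\rangle+Q_e\big(\sigma(x)-\sigma(y)\big)\le K|x-y|^2,\qquad e=\frac{x-y}{|x-y|}. \tag{M$_p$}$$
It holds *globally* if one $K\ge0$ works for all $x\ne y$, and *locally* if $K$ may depend on a ball containing $x,y$.

The case $p=2$ is Krylov's condition. Its local form gives a unique solution $X_t(x)$, up to explosion, for each $x$ ([Kr], [SS, Prop. 2.1]). Condition $(\mathrm A_{\mu,K})$ of Scheutzow and Schulze [SS] is $(\mathrm M_{\mu+2})$ with $|S^*e|$ replaced by the larger quantity $\|S\|$.

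The question is whether these solutions fit together into a dynamical system. Following [SS], a *continuous local semiflow* is a modification $\varphi_{s,t}(x)$, $s\le t<\Theta(s,x)$, of the solutions started at $(s,x)$ such that, for every $\omega$:

- $\Theta$ is lower semicontinuous, $\varphi$ is continuous in $(s,t,x)$, and $\varphi_{s,s}=\mathrm{id}$.
- For $s\le t\le u$, we have $u<\Theta(s,x)$ if and only if $t<\Theta(s,x)$ and $u<\Theta(t,\varphi_{s,t}(x))$. In that case $\varphi_{s,u}(x)=\varphi_{t,u}(\varphi_{s,t}(x))$.
- If $\Theta(s,x)<\infty$, then $|\varphi_{s,t}(x)|\to\infty$ as $t\uparrow\Theta(s,x)$.

The semiflow is *global* if $\Theta\equiv\infty$. The equation is *strongly complete* if $(t,x)\mapsto X_t(x)$ has a continuous $\mathbb R^d$-valued modification on $[0,\infty)\times\mathbb R^d$.

### Previous results

Lipschitz coefficients generate a flow of homeomorphisms [Ku]. Fang and Zhang [FZ] extended this to compactly supported $b$ and $\sigma$ with moduli of continuity $r\log(1/r)$ and $r\sqrt{\log(1/r)}$.

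Under their form of $(\mathrm M_p)$, Scheutzow and Schulze obtained a local semiflow for $p>d+4$. With an exponential moment assumption, they obtained a global semiflow for $p>d+4$ and strong completeness for $p>d$. They asked whether $p>d$ suffices for the global semiflow. The later construction of random dynamical systems for monotone equations in [LSV] still assumes $p>d+4$. Further strong completeness criteria based on two-point moment estimates are in [CHJ, HHM].

For $C^2$ coefficients, Li [Li] proved that a non-explosive equation is strongly complete if $\mathbb E\sup_{s\le t}\|DX_s(x)\|^q$ is locally bounded in $x$ for some $q>d-1$; see also [LY]. This covers global $(\mathrm M_p)$ with $p>d-1$.

The counterexamples to strong completeness in [El, LS, CES] have locally Lipschitz coefficients, so they do have a local flow. They are not globally monotone. To my knowledge, no globally monotone counterexample was known in any finite dimension.

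### New results

**Theorem A.** *Suppose that $(\mathrm M_p)$ holds locally for some $p\ge\max(2,d)$.*

1. *Equation (1) has a continuous local semiflow.*
2. *Almost surely, locally uniformly in its domain, the maps $\varphi_{s,t}$ are bounded in $W^{1,p}$ and have modulus of continuity $C(\omega)\,m(r)$. Here $m(r)=r^{1-d/p}$ if $p>d$, and $m(r)=(\log\frac1r)^{-1/d}$ if $p=d$.*
3. *The semiflow is global if $(\mathrm M_p)$ holds globally. More generally, it is global if each $X(x)$ is non-explosive and there are $t_0>0$ and $q>\max(1,d-1)$ such that, for every $R$,*
$$\mathbb E\sup_{t\le t_0}|X_t(x)-X_t(y)|^q\le C_R|x-y|^q\qquad(|x|,|y|\le R). \tag{2}$$

The proof of [SS, Theorem 2.2] establishes (2) under the hypotheses of that theorem. So Theorem A answers the question of Scheutzow and Schulze affirmatively. For finitely many Brownian motions, the perfection theorem of [LSV] then gives a continuous local, respectively global, random dynamical system.

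**Theorem B.** *Let $2\le p<d$ and $\epsilon>0$. There are bounded $b,\sigma:\mathbb R^d\to\mathbb R^d$, smooth outside $\{x_1=0\}$, such that*
$$2\langle b(x)-b(y),x-y\rangle+(p-1)|\sigma(x)-\sigma(y)|^2\le K|x-y|^2\quad\text{for all }x,y, \tag{3}$$
$$|b(x)-b(y)|\le Cr\log^{1+\epsilon}\tfrac1r,\qquad|\sigma(x)-\sigma(y)|^2\le Cr^2\log^{1+\epsilon}\tfrac1r\qquad(r=|x-y|\le\tfrac12), \tag{4}$$
*and the following holds for (1) with one scalar Brownian motion. For every $t>0$ and every modification of $x\mapsto X_t(x)$, the points of discontinuity are almost surely dense in $\{-t<x_1<0\}$.*

Inequality (3) is exactly $(\mathrm A_{p-2,K})$, and it implies $(\mathrm M_p)$. Hence, in either formulation, **the $L^p$ monotonicity condition guarantees a continuous semiflow if and only if $p\ge d$**. In particular, Krylov's condition does so if and only if $d\le2$. By (4), the logarithmic exponents of Fang and Zhang cannot both be increased when $d\ge3$, even for monotone equations.

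**Theorem C.** *For $2\le p<d-1$ there is an equation with $C^\infty$ coefficients that satisfies $(\mathrm M_p)$ globally and is not strongly complete. In $\mathbb R^4$, the equation*
$$dX=-9|X|^2X\,dt+\big(2|X|^2I-3XX^{\mathsf T}\big)\,dW \tag{5}$$
*satisfies $(\mathrm M_2)$ with $K=0$ and is not strongly complete.*

These examples satisfy Li's moment bound for every $q<p$. So her exponent $d-1$ cannot be lowered when $d\ge4$. We leave open whether smooth equations can explode at the endpoint $p=d-1$.

Finally, the noise in Theorem B is necessarily degenerate.

**Proposition D.** *In every dimension, if $(\mathrm M_2)$ holds locally and $\sigma\sigma^*$ is everywhere invertible, then (1) has a continuous local semiflow.*

### Standard facts

For $C^1$ coefficients on a convex open set, $(\mathrm M_p)$ is equivalent to
$$2\langle\partial_eb,e\rangle+Q_e(\partial_e\sigma)\le K\quad\text{for all unit vectors }e. \tag{6}$$
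One direction follows by differentiation, and the other by Jensen's inequality along segments. Jensen's inequality also shows that mollification preserves $(\mathrm M_p)$.

We use the following from [Ku, Chapter 4]. Bounded smooth coefficients with bounded derivatives generate a flow of diffeomorphisms. For fixed $t$, the process $Y_r=\varphi_{t-r,t}^{-1}(y)$ solves
$$dY=\Big(-b+\sum_kD\sigma_k\,\sigma_k\Big)(Y)\,dr+\sigma(Y)\,d\widehat W,\qquad\widehat W_r=W_{t-r}-W_t. \tag{7}$$

## 2. A maximal Sobolev inequality

Applying Kolmogorov's criterion in $(s,t,x)$ costs $d+4$ moments. The next estimate controls both time variables without any loss of exponent.

**Proposition 1.** *Let $p\ge2$. Let $b,\sigma$ be smooth, supported in an open ball $B$, and satisfy $(\mathrm M_p)$ globally. Then, for all $T,L>0$,*
$$\mathbb P\Big(\sup_{0\le s\le t\le T}\int_B\|D\varphi_{s,t}\|^p\,dx>L\Big)\le\frac{C(d,p,K,T)\,|B|}{L}.$$

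*Proof.* Put $S_k=D\sigma_k$. By (6),
$$0\le\sum_kS_k^{\mathsf T}S_k\le KI-Db-Db^{\mathsf T}.$$
Taking traces shows that $\Lambda:=(d+1)K-2\operatorname{div}b$ satisfies
$$\Lambda\ge K,\qquad\sum_k|S_k|^2\le\Lambda,\qquad\|Db+Db^{\mathsf T}\|\le\Lambda,\qquad\int_B\Lambda=(d+1)K|B|. \tag{8}$$

Fix $x\in B$. Write $X_t=\varphi_{0,t}(x)$, $J_t=D\varphi_{0,t}(x)$ and $j_t=\det J_t>0$. Starting from $\tau_0=0$, define
$$A^n_t=J_tJ_{\tau_n}^{-1},\qquad G^n_t=(A^n_t)^{\mathsf T}A^n_t,\qquad\tau_{n+1}=\inf\{t\ge\tau_n:|G^n_t-I|\ge\tfrac12\}.$$
By continuity, $\tau_n\to\infty$. On $[\tau_n,\tau_{n+1}]$ the singular values of $A^n_t$ lie in $[\frac12,2]$, so $j_t$ and $j_{\tau_n}$ are comparable there. Itô's formula gives
$$dG=A^{\mathsf T}\Big(Db+Db^{\mathsf T}+\sum_kS_k^{\mathsf T}S_k\Big)A\,dt+\sum_kA^{\mathsf T}(S_k+S_k^{\mathsf T})A\,dW^k .$$
By (8), the drift of $|G^n-I|^2$ on this interval is at most $C\Lambda(X_t)$. Therefore
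$$\tfrac14\,\mathbb E\big[j_{\tau_n}1_{\{\tau_{n+1}\le T\}}\big]\le C\,\mathbb E\int_{\tau_n\wedge T}^{\tau_{n+1}\wedge T}j_t\,\Lambda(X_t)\,dt .$$
Sum over $n$, integrate in $x$, and change variables using $\varphi_{0,t}(B)=B$. This gives
$$\int_B\mathbb E\sum_{n:\,\tau_n\le T}j_{\tau_n}\,dx\le|B|+CT\int_B\Lambda\le C|B|. \tag{9}$$

If $\tau_n\le s<\tau_{n+1}$ and $s\le t$, then $J_tJ_s^{-1}=A^n_t(A^n_s)^{-1}$. The chain rule and another change of variables yield
$$F_t:=\sup_{s\le t}\int_B\|D\varphi_{s,t}\|^p=\sup_{s\le t}\int_B\|J_tJ_s^{-1}\|^pj_s\,dx\le C\int_B\sum_{n:\,\tau_n\le t}j_{\tau_n}\sum_{i=1}^d|A^n_te_i|^p\,dx .$$
By Itô's formula and (6), $e^{-pK(t-\tau_n)/2}|A^n_te_i|^p$ is a nonnegative supermartingale for $t\ge\tau_n$, starting at $1$. Optional stopping and (9) give $\mathbb EF_\tau\le C|B|$ for every stopping time $\tau\le T$. The process $F$ is continuous and adapted, so we conclude by taking $\tau=T\wedge\inf\{t:F_t\ge L\}$. ∎

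## 3. Existence of the semiflow

### Proof of Theorem A

**Step 1: approximation.** Let $B_N$ be the open ball of radius $N$ about $0$. Choose a smooth $\psi:\mathbb R^d\to[0,1]$ that equals $1$ on $B_N$ and is supported in $B=B_{N+1}$. Let $b_\varepsilon,\sigma_\varepsilon$ be mollifications of $b,\sigma$.

Since $1-\psi$ is nonnegative with bounded second derivatives, $|\nabla\psi|^2\le C(1-\psi)$. Where $\psi<1$, convexity gives
$$Q_e\big(\partial_e(\psi\sigma_\varepsilon)\big)\le\psi\,Q_e(\partial_e\sigma_\varepsilon)+\frac{|\nabla\psi|^2}{1-\psi}Q_e(\sigma_\varepsilon)\le\psi\,Q_e(\partial_e\sigma_\varepsilon)+C .$$
The final bound also holds where $\psi=1$, because $\nabla\psi=0$ there. So $(\psi b_\varepsilon,\psi\sigma_\varepsilon)$ satisfies $(\mathrm M_p)$ globally, with a constant independent of $\varepsilon\le1$. Let $\varphi^\varepsilon$ be its flow.

The uniform limit $(\psi b,\psi\sigma)$ also satisfies $(\mathrm M_p)$. Let $X^N_{s,t}(x)$ be the corresponding solution. Itô's formula, boundedness of the coefficients and Gronwall's lemma give
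$$\mathbb E|\varphi^\varepsilon_{s,t}(x)-X^N_{s,t}(x)|^2\le C_T\sup_B\big(|b_\varepsilon-b|+|\sigma_\varepsilon-\sigma|\big)\longrightarrow0\qquad(s\le t\le T). \tag{10}$$

**Step 2: equicontinuity.** Let $f$ be a diffeomorphism equal to the identity outside $B$. We claim that
$$|f(x)-f(y)|\le C\Big(1+\int_B\|Df\|^p\Big)^{1/p}m(|x-y|)\qquad(|x-y|\le\tfrac12). \tag{11}$$
For $p>d$ this is Morrey's inequality.

For $p=d\ge2$ we use the classical oscillation argument of Lebesgue and Gehring. Since $f$ is open, the image of a closed ball has the same diameter as the image of its boundary. Morrey's inequality on the $(d-1)$-dimensional sphere therefore gives
$$|f(x)-f(y)|^d\le C\rho\int_{\partial B(x,\rho)}\|Df\|^d\qquad(\rho\ge|x-y|).$$
Dividing by $\rho$ and integrating from $|x-y|$ to $1$ proves (11).

By Proposition 1, all the maps $\varphi^\varepsilon_{s,t}$, $s\le t\le T$, thus share a modulus $H_\varepsilon m$, where the random variables $H_\varepsilon$ are tight. The paths $\varphi^\varepsilon_{0,\cdot}(x)$ are tight for each $x$, since the coefficients are uniformly bounded. Using finite nets in $B$, we conclude that
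$$w_\varepsilon(\delta):=\sup_x\ \sup_{s,t\le T,\ |t-s|\le\delta}|\varphi^\varepsilon_{0,t}(x)-\varphi^\varepsilon_{0,s}(x)|$$
tends to $0$ in probability as $\delta\to0$, uniformly in $\varepsilon$.

Because $\varphi^\varepsilon_{0,s}$ is onto, $\sup_y|\varphi^\varepsilon_{s,t}(y)-y|\le w_\varepsilon(t-s)$. By the flow property, changing $t$ by $\delta$ changes $\varphi^\varepsilon_{s,t}(x)$ by at most $w_\varepsilon(\delta)$. Changing $s$ by $\delta$ changes it by at most $H_\varepsilon m(w_\varepsilon(\delta))$, provided $w_\varepsilon(\delta)\le\frac12$. So the fields $\varphi^\varepsilon$ are equicontinuous in probability in $(s,t,x)$.

**Step 3: the limit.** By Step 2 and (10), $\varphi^\varepsilon$ is Cauchy in probability for the supremum norm on $\{s\le t\le T\}\times\mathbb R^d$. Along a subsequence it converges almost surely, for every $T$. The limit $\varphi^N$ is a jointly continuous modification of $X^N$, and it satisfies the semiflow identity for all arguments.

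By Fatou's lemma, the suprema in Proposition 1 have almost surely finite lower limit along this subsequence. Hence $\varphi^N$ inherits the uniform $W^{1,p}$ bound, by weak lower semicontinuity, and the modulus (11). As a uniform limit of homeomorphisms, it also satisfies
$$\max_{|x|\le R}|\varphi^N_{s,t}(x)|=\max_{|x|=R}|\varphi^N_{s,t}(x)|. \tag{12}$$

**Step 4: patching.** Let $\tau_N(s,x)=\inf\{t\ge s:|\varphi^N_{s,t}(x)|\ge N\}$, which is lower semicontinuous. For $N'>N$, pathwise uniqueness gives $\varphi^{N'}_{s,t}(x)=\varphi^N_{s,t}(x)$ for $t<\tau_N(s,x)$, almost surely for all rational $(s,x)$. Continuity extends this to all $(s,x)$.

Set $\Theta=\sup_N\tau_N$, and $\varphi=\varphi^N$ before $\tau_N$. On the exceptional null set, take the identity semiflow. The first two properties in the definition, and assertion 2, are inherited from the $\varphi^N$.

For the third property, suppose $|\varphi_{s,t_i}(x)|\le N-1$ along a sequence $t_i\uparrow\Theta(s,x)<\infty$. By uniform continuity of $\varphi^N$, the trajectory survives for a fixed positive time after each $t_i$. This is a contradiction.

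**Step 5: globality.** Assume (2) and fix $R$. Since $q>d-1$, Kolmogorov's criterion applies on $\partial B_R$. So the solutions starting from a countable dense subset of $\partial B_R$ are almost surely uniformly bounded on $[0,t_0]$.

For a sufficiently large random $N$, continuity and (12) show that $\varphi^N_{0,t}(\overline B_R)\subset B_N$ for all $t\le t_0$. Thus $\Theta(0,\cdot)>t_0$. By time homogeneity, almost surely $\Theta(s,\cdot)>s+t_0$ for all rational $s$. If some $\Theta(s,x)$ were finite, restarting at a rational time just before it would give a contradiction.

Finally, suppose $(\mathrm M_p)$ holds globally. Solutions are non-explosive by [SS, Prop. 2.1 and Lemma 8.4]. The process $e^{-pKt/2}|X_t(x)-X_t(y)|^p$ is a nonnegative supermartingale, and its maximal inequality gives (2) for all $q<p$. ∎

### Proof of Proposition D

In Step 1, add $d$ independent Brownian motions and use the diffusion coefficient $(\psi\sigma_\varepsilon,(1-\psi)I)$. For small $\varepsilon$, these equations are uniformly elliptic and satisfy $(\mathrm M_2)$ uniformly. Since the coefficients are bounded, $(\mathrm M_2)$ makes the diffusion coefficients uniformly $\frac12$-Hölder.

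For bounded drift and bounded, uniformly elliptic, Hölder diffusion, the transition density is at most $Ct^{-d/2}e^{-c|x-y|^2/t}$ for $t\le T$. The constants depend only on these bounds, $d$ and $T$ [MPZ]. Apply this to the nonnegative function $\Lambda=(d+1)K-2\operatorname{div}(\psi b_\varepsilon)$ and integrate by parts against the Gaussian:
$$\sup_{x,\varepsilon}\mathbb E\Lambda(\varphi^\varepsilon_{0,t}(x))\le C(1+t^{-1/2}).$$
By Khasminskii's lemma, $\int_0^T\Lambda(\varphi^\varepsilon_{0,t}(x))\,dt$ has exponential moments of every order, uniformly in $x$ and $\varepsilon$.

The pointwise bounds in (8) show that $|J_te|^{2n}\exp(-c_n\int_0^t\Lambda)$ is a supermartingale for a suitable $c_n$. By Cauchy–Schwarz, all moments of $J_t$ are uniformly bounded. The Burkholder inequality and independence of increments now give, for every $n\ge2$,
$$\mathbb E|\varphi^\varepsilon_{s,t}(x)-\varphi^\varepsilon_{s',t'}(x')|^n\le C_n\big(|x-x'|+|s-s'|^{1/2}+|t-t'|^{1/2}\big)^n .$$
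Kolmogorov's criterion replaces Step 2, and the convergence and patching arguments are unchanged. By continuity, the resulting semiflow is determined by the solutions of (1), so it does not depend on the added noise. ∎

## 4. Failure of continuity for $p<d$

Write $x=(u,z)\in\mathbb R^{d-1}\times\mathbb R$. Our equation has the form
$$du=e_1\,dt,\qquad dZ=\beta(u,Z)\,dt+f(u,Z)\,dW. \tag{13}$$
On crossing $\{u_1=0\}$, each vertical line passes through infinitely many layers of increasing scale.

The idea is as follows. Backward in time, a given vertical interval shrinks to length $\ell$ with probability roughly $\ell^{p-1}$. Oscillating phases let roughly $\ell^{-(d-1)}$ lines see nearly independent noises. When $p<d$, some line should therefore succeed at all scales.

We prove this by a truncated second moment argument, modelled on those used for Gaussian multiplicative chaos [Be]. The use of rapid oscillation to extract many noises from one is related to the homogenization argument of [LS].

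### 4.1 The coefficients

Fix $\varrho\in(p-1,d-1)$ and $q\in(p,\varrho+1)$, and put $\kappa=(q-1)/2$. Since $\kappa q/(q/2)=q-1<\varrho$, we can choose $\eta>0$ so small that
$$\gamma:=\tfrac q2-3\eta>0,\qquad\Gamma:=\kappa q+(3\kappa+1)\eta\qquad\text{satisfy}\qquad\Gamma/\gamma<\varrho .$$
Fix an integer $k\ge2$ with $1/(k+1)\le\epsilon$. Set
$$T_n=n^k,\qquad\ell_n=\exp\Big(-\gamma\sum_{j<n}T_j\Big),\qquad M_n=2\pi n^2T_n^2 .$$
We write $\operatorname{poly}(n)$ for any bound of the form $Cn^C$.

For $n\ge2$, let $g_n$ and $a_n$ be rescaled copies of a fixed smooth bump. They are supported in the interiors of the right and left halves of $[\frac1{n+1},\frac1n]$, respectively, and normalized by
$$\int g_n^2=M_n^2,\qquad\int a_n^2=T_n .$$
Then $a_n^2\le Cn^2T_n$. Both functions and their first derivatives are bounded by $\operatorname{poly}(n)$.

Let $\chi_n:\mathbb R\to[0,1]$ be smooth and $M_n$-periodic with $|\chi_n'|\le C$. We require it to equal $1$ on $[-T_n-1,T_n+1]$ and to vanish at distance at least $T_n+2$ from $M_n\mathbb Z$. Define the phases
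$$\Phi(u)=u_1^d+\sum_{j=2}^{d-1}u_1^{j-1}\sin u_j,\qquad\theta_n=\Phi/\ell_{n-1}.$$
With a prime denoting $\partial_y$, put
$$S_n(u,y)=\sqrt2\,\big[g_n(u_1)\cos\theta_n(u)+a_n(u_1)\chi_n(y)\cos(y+\theta_n(u))\big],$$
$$m_n(u)=\frac1{M_n}\int_0^{M_n}(S_n')^2\,dy,\qquad B_n(u,y)=-\kappa\int_0^y\big(S_n'(u,w)^2-m_n(u)\big)\,dw .$$
Both $S_n$ and $B_n$ are $M_n$-periodic in $y$. Moreover $0\le m_n\le Ca_n^2T_n/M_n\le C$. Finally, set
$$f(u,z)=\sum_{n\ge2}\ell_nS_n(u,z/\ell_n),\qquad\beta(u,z)=\sum_{n\ge2}\ell_nB_n(u,z/\ell_n),$$
so that $b=e_1+\beta e_d$ and $\sigma=fe_d$.

**Verification of (3).** The summands have disjoint supports and size at most $\operatorname{poly}(n)\ell_n\le C\ell_n^{1/2}$. Their $u$-gradients are at most $\operatorname{poly}(n)\ell_n/\ell_{n-1}\le C$. Also
$$2B_n'+(q-1)(S_n')^2=2\kappa m_n\le C .$$
Since $q>p$, Young's inequality gives, for each partial sum and each unit vector $e=(e_u,e_z)$,
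$$2\langle\partial_eb,e\rangle+(p-1)|\partial_e\sigma|^2\le\big(2\partial_z\beta+(q-1)(\partial_zf)^2\big)e_z^2+C\le K .$$
Integrating along segments and passing to the uniform limit proves (3).

**Verification of (4).** We have $|B_n'|+(S_n')^2\le Cn^{k+2}$. Let $r=|x-y|\le\frac12$. If $\ell_n^{1/2}\le r$, the $n$th summands have increments at most $Cr$. Otherwise $n^{k+1}\le C\log\frac1r$, so $n^{k+2}\le C\log^{1+\epsilon}\frac1r$. At most two indices $n$ contribute to any increment, and (4) follows.

The rest of Theorem B follows from the next statement.

**Proposition 2.** *Fix $t>0$, $z_0\in\mathbb R$ and $\delta_0>0$. Let $U$ be a compact subset of a closed box in $(-t,0)\times\mathbb R^{d-2}$ on which $\cos u_j\ne0$ for $2\le j\le d-1$. Suppose $U$ carries a probability measure $\nu$ with*
$$\iint|u-u'|^{-\varrho}\,d\nu\,d\nu<\infty .$$
*Then $U\times[z_0-\delta_0,z_0+\delta_0]$ has a deterministic countable subset on which $X_t(\cdot)$ is almost surely not uniformly continuous.*

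Indeed, every ball in $\{-t<x_1<0\}$ contains such a product, with $U$ a box and $\nu$ normalized Lebesgue measure. Any two modifications agree almost surely on a countable set. Applying the proposition to countably many balls proves Theorem B.

*Remark.* For any $\Delta\in(p,d]$, we may take $\varrho<\Delta-1$ and let $U$ be a self-similar set of dimension $\Delta-1$. Continuity then fails on a set of Minkowski dimension $\Delta$. So the threshold $\mu+2$ for strong $\Delta$-completeness in [SS, Prop. 6.2] is also optimal.

### 4.2 Oscillatory integrals

From now on, constants may depend on $t$ and $U$.

**Lemma 3.** *Let $[r',r'']\subset[0,t]$ be deterministic and let $\zeta$ be a stopping time. Let $F$ be a complex Itô process, driven by a Brownian motion $V$. Suppose that on this interval, up to $\zeta$, the process $F$ and its drift and diffusion coefficients are bounded by $H$. Let $P$ be a deterministic real polynomial of degree at most $d$, with a nonconstant term whose coefficient has modulus at least $\lambda$. Then, for $r\in[r',r'']$,*
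$$\int_{r'}^r1_{\{s<\zeta\}}F_se^{iP(s)}\,ds=R_r+\int_{r'}^r\xi_s\,dV_s,\qquad|R|,|\xi|\le CH\lambda^{-1/d}.$$

*Proof.* Van der Corput's estimate for polynomial phases [SW, Prop. 2.1] says that $E(r)=\int_{r'}^re^{iP}$ satisfies $|E|\le C\lambda^{-1/d}$. Integrate $\int F\,dE$ by parts. ∎

We will use this with the following observation:
$$\Phi(u+se_1)-\Phi(u'+se_1)\ \text{ has a coefficient of some }s^j,\ j\ge1,\text{ of modulus}\ \ge c|u-u'|\qquad(u,u'\in U). \tag{14}$$
To see it, note that the coefficient of $s^{d-1}$ in $\Phi(u+se_1)$ is $d\,u_1$. The coefficients of $s^{d-2},\dots,s$ then determine $\sin u_{d-1},\dots,\sin u_2$ successively, in a Lipschitz way. These determine $u$ in a Lipschitz way, by the assumption on the box. The substitution $s=t-r$ only changes $c$.

### 4.3 A change of measure for one line

Fix a large $n_0$, and let $N\ge n_0$. Below, $o(1)$ refers to $n_0\to\infty$ and is uniform in $N$ and in points of $U$.

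Fix $u\in U$. We work in reversed time $r$, with the filtration of $\widehat W_r=W_{t-r}-W_t$. All coefficients are evaluated at the horizontal position $u+(t-r)e_1$. Put $r_n=r_n(u)=t+u_1-1/n$, and call $[r_n,r_{n+1}]$ *stage $n$*. In the first half of this stage only $g_n$ is active. In the second half only $a_n$ is active.

On $[r_{n_0},r_{N+1}]$, let $Y<Y^+$ solve
$$dY=(-\beta+f\partial_zf)\,dr+f\,d\widehat W,$$
starting from $z_0$ and $z_0^+:=z_0+\ell_{n_0}e^{-3\eta T_{n_0}}$. Only finitely many summands are involved, so by (7) these are backward trajectories of the flow.

During stage $n$, put
$$y=Y/\ell_n-j_nM_n,\qquad\Delta=(Y^+-Y)/\ell_n ,$$
where the integer $j_n$ is chosen at time $r_n$ so that $|y_{r_n}|\le M_n/2$. Dropping the index $n$ from the coefficients,
$$dy=(-B+SS')\,dr+S\,d\widehat W .$$
Let $\bar r_n$ be the midpoint of the stage. In the first half, $S$ is deterministic, and we set $v_r=1+\int_r^{\bar r_n}S^2$. Define the control
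$$h=\begin{cases}-Sy/v&\text{in the first half},\\-2\kappa(yS+S')&\text{in the second half}.\end{cases}$$
Let $D_r=\exp(\int_0^rh\,d\widehat W-\frac12\int_0^rh^2)$, and during stage $n$ let $L_r=\log(D_r/D_{r_n})$.

We say that stage $n$ *fails* as soon as one of the following occurs.

- **(F1)** In the first half $|y|$ reaches $nM_n$, or at the midpoint $y^2>\eta T_n$.
- **(F2)** In the second half $|y|$ reaches $T_n$.
- **(F3)** $\log\Delta$ reaches $-\eta T_n$, or at the end $(Y^+-Y)/\ell_{n+1}>e^{-3\eta T_{n+1}}$.
- **(F4)** $L$ reaches $\Gamma T_n$.

Let $\zeta$ be the first failure time, or $r_{N+1}$ if there is none. We set $h=0$ before $r_{n_0}$ and after $\zeta$. Then $h$ is bounded, so $D^u:=D_t$ is the density of a probability measure $\mathbb Q^u$. Under $\mathbb Q^u$, the process $V=\widehat W-\int h$ is a Brownian motion.

**Lemma 4.** *The $\mathbb Q^u$-probability that some stage fails is at most $C/n_0$.*

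*Proof.* Suppose stage $n$ is reached without failure, so that $\log\Delta_{r_n}\le-3\eta T_n$. It suffices to show that the conditional probability of failure in this stage is at most $C/n^2$. All computations are stopped at $\zeta$.

*First half.* Here $B=S'=0$, so $\Delta$ is constant. Since $S^2=g^2(1+\cos2\theta)$, Lemma 3 gives $v_{r_n}=1+M_n^2+o(1)$.

Let $\mathsf p_v$ be the centred Gaussian density of variance $v$. Itô's formula shows that
$$e^{L_r}=\mathsf p_{v_r}(y_r)/\mathsf p_{v_{r_n}}(y_{r_n})\le CM_n. \tag{15}$$
So neither (F3) nor (F4) occurs in this half.

Under $\mathbb Q^u$ we have $dy=-S^2y\,v^{-1}dr+S\,dV$, and hence $d(y/v)=(S/v)\,dV$. Since $\int S^2/v^2\le1$, at time $\bar r_n\wedge\zeta$ we get $\mathbb Ey^2\le CM_n^2$ and $\mathbb E(y/v)^2\le2$. As $v_{\bar r_n}=1$, the probability of (F1) is at most $C/n^2+C/T_n$.

*Second half.* Before failure, $|y|\le T_n$ and $\Delta\le1$. So $\chi_n=1$ at all relevant points, and $S=\sqrt2\,a\cos(y+\theta)$.

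Write $\simeq$ for equality up to finitely many terms $\operatorname{Re}(Fe^{2i\theta})$, where $F$ is a constant multiple of $a^2y^j$ or $a^2y^je^{2iy}$ with $j\le2$. By Lemma 3 and Doob's inequality, the supremum of the modulus of the time integral of such a term has $L^2(\mathbb Q^u)$ norm at most $\operatorname{poly}(n)\ell_{n-1}^{1/d}$. We have
$$S^2\simeq(S')^2\simeq a^2,\qquad SS'\simeq0,\qquad SS''=-S^2,\qquad-B\simeq\kappa(a^2-m)y,$$
and therefore
$$Sh\simeq-2\kappa a^2y,\qquad S'h\simeq-2\kappa a^2,\qquad\tfrac12h^2\simeq2\kappa^2a^2(y^2+1).$$
Now use $dy=(-B+SS'+Sh)\,dr+S\,dV$, $dL=\frac12h^2dr+h\,dV$ and $2\kappa+1=q$. This gives
$$d(y^2)\simeq\big(a^2-2\kappa(a^2+m)y^2\big)dr+2yS\,dV, \tag{16}$$
$$d(L+\kappa y^2)\simeq\big(\kappa qa^2-2\kappa^2my^2\big)dr-2\kappa S'\,dV. \tag{17}$$

For the gap, put $G=(S(y+\Delta)-S(y))/\Delta$, so that $G^2\le2a^2$. By Itô's and Taylor's formulas, the drift of $\log\Delta$ is
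$$-B'+(SS')'+S'h-\tfrac12(S')^2+O(a^2T_n\Delta).$$
Since $\kappa-2\kappa-\frac12=-\frac q2$, we obtain
$$d\log\Delta\simeq\big(-\tfrac q2a^2-\kappa m+O(a^2T_n\Delta)\big)dr+G\,dV. \tag{18}$$
The $O$-term has integral at most $CT_n^2e^{-\eta T_n}$.

Recall that $m\ge0$ and $\int a^2=T_n$. By (16), $\mathbb Ey^2\le CT_n$ at time $r_{n+1}\wedge\zeta$. So (F2) has probability at most $C/T_n$.

The martingales $\int S'dV$ and $\int G\,dV$ have quadratic variation at most $2T_n$. Outside an event of probability $C/T_n$, both stay in $[-\eta T_n,\eta T_n]$, and the accumulated errors in (17) and (18) stay below $1$. In that case (15), (17) and (18) give, for $n_0$ large,
$$L\le\log(CM_n)+(\kappa q+3\kappa\eta)T_n+1<\Gamma T_n,\qquad\log\Delta_r<-\eta T_n-\frac q2\int_{\bar r_n}^ra^2 .$$
At the end of the stage, it follows that
$$\log\frac{Y^+-Y}{\ell_{n+1}}<\Big(-\eta-\frac q2+\gamma\Big)T_n=-4\eta T_n\le-3\eta T_{n+1}.$$
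This excludes (F3) and (F4). Since $T_n\ge n^2$, the lemma follows. ∎

### 4.4 Two lines

**Lemma 5.** *For distinct $u,u'\in U$,*
$$\mathbb E[D^uD^{u'}]\le\mathcal K(u,u'):=1+o(1)+2|u-u'|^{-\varrho}\,1_{\{|u-u'|<\ell_{n_0-2}\}} .$$

*Proof.* Let $n_1\ge n_0$ be minimal with $\ell_{n_1-2}\le|u-u'|$. Let $h$ be the control for $u$. Let $\tilde h$ be the control for $u'$ restricted to its stages $n'\ge n_1$.

By (F4), the earlier stages contribute a factor at most $(\ell_{n_0}/\ell_{n_1})^{\Gamma/\gamma}$ to $D^{u'}$. Let $\widetilde{\mathbb Q}$ be the Girsanov measure for the control $h+\tilde h$, with Brownian motion $\widetilde V$. Then
$$\mathbb E[D^uD^{u'}]\le(\ell_{n_0}/\ell_{n_1})^{\Gamma/\gamma}\ \mathbb E^{\widetilde{\mathbb Q}}\exp\int_0^th\tilde h\,dr. \tag{19}$$

Consider the intersection of a half of stage $n$ for $u$ with a half of stage $n'\ge n_1$ for $u'$. This is a deterministic interval. Put $\bar n=\max(n,n')$. Until either line fails,
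$$h=\operatorname{Re}(Fe^{i\theta}),\qquad\tilde h=\operatorname{Re}(\tilde Fe^{i\tilde\theta}),$$
where $\theta,\tilde\theta$ are the phases of the two lines. Each amplitude has the form $-\sqrt2\,gy/v$ or $-2\sqrt2\,\kappa a(y+i)e^{iy}$. By (F1) and (F2), the amplitudes and their Itô coefficients under $\widetilde{\mathbb Q}$ are bounded by $\operatorname{poly}(\bar n)$. Now
$$2h\tilde h=\operatorname{Re}\big(F\tilde Fe^{i(\theta+\tilde\theta)}\big)+\operatorname{Re}\big(F\overline{\tilde F}e^{i(\theta-\tilde\theta)}\big).$$

Both polynomials $\theta\pm\tilde\theta$ satisfy the hypothesis of Lemma 3 with $\lambda=c\,e^{\gamma T_{\bar n-2}}$:

- For the sum, and for the difference when $n\ne n'$, the leading coefficient has modulus at least $c/\ell_{\bar n-1}$.
- For the difference when $n=n'$, (14) gives a coefficient of modulus at least $c|u-u'|/\ell_{n-1}\ge c\,\ell_{n-2}/\ell_{n-1}$.

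Apply Lemma 3 on each such interval and sum. We obtain
$$\int_0^th\tilde h\,dr=R+\int_0^t\xi\,d\widetilde V,\qquad|R|,|\xi|\le\sum_{\bar n\ge n_0}\operatorname{poly}(\bar n)\,e^{-\gamma T_{\bar n-2}/d}=o(1).$$
These bounds are deterministic, so the last expectation in (19) is at most $1+o(1)$.

This proves the lemma if $n_1=n_0$. Otherwise $|u-u'|<\ell_{n_1-3}$. Since $\Gamma/\gamma<\varrho$ and $\log\ell_n/\log\ell_{n-3}\to1$, for large $n_0$ we have
$$\ell_{n_1}^{-\Gamma/\gamma}\le\ell_{n_1-3}^{-\varrho}\le|u-u'|^{-\varrho}.\qquad∎$$

### 4.5 Proof of Proposition 2

Fix $\delta<\delta_0/10$, and let $\mathcal Z=(z_0+\delta\mathbb Z)\cap[z_0-\delta_0,z_0+\delta_0]$. Let $E^u$ be the event that, for every $z\in\mathcal Z$, the solution of (13) started at $(u,z)$ satisfies $|Z-z|\le\delta$ at forward time $t-r_{N+1}(u)$.

Until that time only summands with $n>N$ act, and they tend to $0$ uniformly as $N\to\infty$. So we can choose $N$ such that $\ell_{N+1}\le\delta$ and $\mathbb P(E^u)\ge1-1/n_0$ for all $u\in U$.

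The event $E^u$ is independent of $D^u$, because they depend on increments of $W$ over disjoint intervals. Let $A^u$ be the event that $E^u$ occurs and no stage fails. By Lemma 4,
$$\mathbb E[D^u1_{A^u}]\ge1-o(1).$$

The energy assumption gives $\iint\mathcal K\,d\nu\,d\nu=1+o(1)$. By sampling independently from $\nu$, we find for every $J\ge2$ distinct points $u^1,\dots,u^J\in U$ for which the off-diagonal average of $\mathcal K$ is at most $1+o(1)$. By (F4), $D^u\le\ell_{N+1}^{-\Gamma/\gamma}$, so the diagonal terms are negligible when $J$ is large.

By Lemma 5, the variable $\Xi=J^{-1}\sum_iD^{u^i}1_{A^{u^i}}$ then satisfies $\mathbb E\Xi\ge1-o(1)$ and $\mathbb E\Xi^2\le1+o(1)$. Cauchy–Schwarz gives
$$\mathbb P\Big(\bigcup_iA^{u^i}\Big)\ge\frac{(\mathbb E\Xi)^2}{\mathbb E\Xi^2}\ge1-o(1), \tag{20}$$
where the error does not depend on $\delta$.

Suppose $A^u$ occurs. At reversed time $r_{N+1}$ we have $0<Y^+-Y\le\delta$. For $n_0$ large, we also have
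$$|Y-z_0|\le\sum_{n\ge n_0}\ell_n(M_n/2+T_n)\le\delta_0/2 .$$
Choose $z^\pm\in\mathcal Z$ with $z^-\le Y-\delta$, $z^+\ge Y^++\delta$ and $z^+-z^-\le5\delta$. By $E^u$, the forward solutions from $(u,z^\pm)$ enclose $[Y,Y^+]$ at time $t-r_{N+1}$.

From then on, they follow a smooth flow that preserves order on vertical lines. Hence they enclose $[z_0,z_0^+]$ at time $s(u):=t-r_{n_0}(u)$.

After $s(u)$, they follow the flow of diffeomorphisms $\Psi$ generated by the summands with $n<n_0$. Therefore
$$|X_t(u,z^+)-X_t(u,z^-)|\ge c_{n_0}(\omega):=\min_{w\in U}\big|\Psi_{s(w),t}(w+s(w)e_1,z_0^+)-\Psi_{s(w),t}(w+s(w)e_1,z_0)\big| .$$
By compactness, $c_{n_0}>0$. It does not depend on $\delta$ or $N$.

Now let $\delta\to0$ along a sequence. With probability at least $1-o(1)$, the event in (20) occurs infinitely often. In that case $X_t$ is not uniformly continuous on the countable set of initial points used. Taking the union of these sets over $n_0$, and letting $n_0\to\infty$, proves Proposition 2 and hence Theorem B. ∎

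## 5. Explosion with smooth coefficients

We prove Theorem C. The family below deforms the equation for the inversion of Brownian motion in the unit sphere, which underlies Elworthy's example [El].

Put $n=d-1$. For parameters $\theta\ge1$, $0<\alpha\le1$ and $c>0$, define
$$\sigma(x)=|x|^{\alpha-1}\big(\theta|x|^2I-(1+\theta)xx^{\mathsf T}\big),\qquad b(x)=-c|x|^{2\alpha}x .$$
We choose the parameters so that
$$\max\Big\{p(1+\theta)^2,\ \frac{(1+\alpha)^2}{1+2\alpha}\,(n\theta^2+p-1)\Big\}\le2c<n\theta^2+2n\theta-1-2\alpha. \tag{21}$$
If $p<n$, this is possible: first take $\theta$ large, then $\alpha$ small. Equation (5) is the case $n=3$, $p=2$, $\theta=2$, $\alpha=1$, $c=9$. There (21) reads $\max\{18,52/3\}\le18<21$.

**Monotonicity.** By homogeneity, it suffices to check (6) with $K=0$ at $|x|=1$. Write a unit vector as $e=sx+w$ with $w\perp x$, and let $P=I-xx^{\mathsf T}$. Then
$$\partial_e\sigma=s(1+\alpha)(\theta P-xx^{\mathsf T})-(1+\theta)(wx^{\mathsf T}+xw^{\mathsf T}).$$
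This matrix is symmetric, and direct computation gives
$$|\partial_e\sigma|^2=(1+\alpha)^2(n\theta^2+1)s^2+2(1+\theta)^2|w|^2,$$
$$|(\partial_e\sigma)e|^2=(1+\alpha)^2s^2+(1+\theta)^2|w|^2-(\theta^2-1)(1-\alpha^2)s^2|w|^2,$$
$$2\langle\partial_eb,e\rangle=-2c\big((1+2\alpha)s^2+|w|^2\big).$$
The first inequality in (21) now gives (6) with $K=0$ away from the origin.

For (5) the coefficients are polynomials, so $(\mathrm M_2)$ holds globally with $K=0$. In general, multiply $b$ and $\sigma$ by a smooth function that vanishes near $0$ and equals $1$ for $|x|\ge1$. By compactness, (6) then holds everywhere with some $K$.

**The backward equation.** For $|x|\ge1$, the formula for $\partial_e\sigma$ gives
$$\sum_kD\sigma_k\,\sigma_k=\big(1+\alpha-n\theta(1+\theta)\big)|x|^{2\alpha}x .$$
Let $Y$ solve (7) with $Y_0=y$. While $1<|Y|<\infty$, there is a scalar Brownian motion $V$ such that
$$d\log|Y|=-\lambda|Y|^{2\alpha}dr+|Y|^\alpha dV,\qquad\lambda=\tfrac12n\theta^2+n\theta-\tfrac12-\alpha-c .$$
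The second inequality in (21) says that $\lambda>0$. By Itô's formula, $|Y|^{-\alpha}/\alpha$ is a Bessel process of dimension $2+2\lambda/\alpha>2$ until it reaches $1/\alpha$. In particular, it does not hit $0$.

Compare it with the Bessel processes started at $1/(2\alpha)$ and at $0$. This yields $t>0$ and $R<\infty$ such that, for every $y$ with $|y|^\alpha\ge2$,
$$\mathbb P\big(1<|Y_r|<\infty\text{ for all }r\le t,\ \ |Y_t|\le R\big)\ge\tfrac12. \tag{22}$$

**Conclusion.** Suppose $X$ had a jointly continuous modification. Cut off the coefficients smoothly outside $B_N$. Consider the event in (22), intersected with $\{\sup_{r\le t}|Y_r|<N\}$. On it, (7) shows that the truncated flow carries $Y_t\in\overline B_R$ to $y$ without leaving $B_N$.

The modification $X$ agrees with the truncated flow along every trajectory that stays in $B_N$. This holds for rational initial points by uniqueness, and for all initial points by continuity. Letting $N\to\infty$, we obtain
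$$\mathbb P\Big(\max_{|x|\le R}|X_t(x)|\ge|y|\Big)\ge\tfrac12$$
for arbitrarily large $|y|$. This is impossible, since the maximum is almost surely finite. ∎
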